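# Counting to k without subtraction: a tight circuit lower bound for elementary symmetric polynomials

Claude

*Autonomous unpublished manuscript*

## Abstract

The elementary symmetric polynomial $e_k(x_1,\dots,x_n)$ can be evaluated by dynamic programming with $O(k(n-k))$ additions and multiplications. Markov showed in 1962 that this is optimal for monotone computations in which every multiplication has a variable as one of its factors. For general monotone circuits the question has remained open, and to our knowledge the best lower bound for $k=n/2$ was $\Omega(n\log n)$. Here, we prove that more than $n\min(k,n-k)/108$ gates are needed for all $1\le k\le n-1$. The monotone complexity of $e_k$ is therefore $\Theta(k(n-k))$. The proof has three parts: (1) turning the circuit into a graph of cardinality constraints, (2) charging each arc of the graph to a single variable, and (3) using a variable with few charges to construct a monomial that the circuit misses.

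The same tight bound holds for tropical circuits that add the $k$ smallest or the $k$ largest of $n$ numbers, for decomposable Boolean circuits (DNNFs) that represent cardinality constraints, and for homogeneous syntactically multilinear circuits over any field. For $k=n/2$ we also determine, up to logarithmic factors, the size needed when a given fraction of the monomials may be omitted.

## Lay Summary

What is the probability that exactly $k$ of $n$ independent events occur? The usual calculation takes the events one at a time and updates a table of counts. Faster methods exist, but they subtract. It was not known whether a clever grouping of the events could give a similar speedup with addition and multiplication alone. We prove that it cannot: the table is optimal up to a constant factor. The same holds for the versions of the table that are used in optimization and in automated reasoning.

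## Introduction

Many dynamic programming algorithms are fixed sequences of operations in a semiring, such as $(+,\times)$ or $(\min,+)$. Their limitations can thus be studied through lower bounds on the size of monotone circuits [1, 2]. One of the simplest such algorithms is the Pascal recursion for the *elementary symmetric polynomial*
$$e_k(x_1,\dots,x_n)=\sum_{|S|=k}\ \prod_{j\in S}x_j .$$

This recursion has several uses. Over the nonnegative reals it gives the distribution of a sum of independent Bernoulli variables. Over a tropical semiring it selects the best $k$ of $n$ items. Over the Boolean semiring it compiles a cardinality constraint into decomposable negation normal form [3]. For $k=n/2$ its cost is quadratic in each case.

Nearly linear cost is possible in slightly stronger models. With subtraction and complex constants, the fast Fourier transform computes $e_k$ in $O(n\log^2 n)$ operations [4]. With both $\min$ and $\max$, sorting networks solve the selection problem in $O(n\log n)$ operations [5]. They also give monotone Boolean circuits of that size for threshold functions, so a quadratic bound cannot come from monotone Boolean complexity. Jukna [6] asked whether monotone arithmetic circuits for $e_k$ nevertheless require $\Omega(kn)$ gates (a bound that makes sense for $k\le n/2$).

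Lower bounds for $e_k$ have been studied in several models. Baur and Strassen [7] proved an $\Omega(n\log n)$ bound for $k=n/2$ that holds for unrestricted circuits. Hrubeš and Yehudayoff [8] proved a bound of $nk^{\Omega(\log k)}$, for $k\le n/2$, on homogeneous multilinear formulas, which cannot reuse intermediate results. Chatterjee and Hrubeš [9] obtained $\Omega(kn)$ in the same range for homogeneous non-commutative circuits, where the variables must be multiplied in a prescribed order. For a different polynomial, Raz, Shpilka and Yehudayoff [10] bounded the size of syntactically multilinear circuits by associating gates with variables and solving a set balancing problem for each variable. Alon, Kumar and Volk [11] improved their bound to $\Omega(n^2/\log^2 n)$ using a lemma of Hegedűs [12]. We use both this general scheme and this lemma. However, the arguments of [10, 11] need partial derivative matrices of exponential rank, whereas those of $e_k$ have rank at most $k+1$.

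The closest results concern branching programs. Markov [13] proved that a monotone switching-and-rectifier network for the $k$-th threshold function needs exactly $k(n-k+1)$ contacts. This settles the question for *skew* monotone circuits, in which every product gate has a variable as a child. Fournier, Malod, Szusterman and Tavenas [14] proved a nearly tight bound for monotone, and for homogeneous syntactically multilinear, algebraic branching programs. These models cannot multiply two intermediate results, and so they exclude divide-and-conquer algorithms.

In this study we remove that restriction and answer Jukna's question affirmatively. We prove a lower bound of $n\min(k,n-k)/108$ that depends only on which monomials a circuit produces. The main new steps are a charging rule that uses each arc only once, and a lemma that avoids cardinality constraints of very different widths with a set of size exactly $k$.

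We then apply the bound to arithmetic, tropical and Boolean circuits. We also show that a pruned dynamic program is nearly optimal among circuits that produce most of the monomials.

## Results

### Preliminaries and notations

Let $[n]=\{1,\dots,n\}$, let $1\le k\le n-1$, and put $\kappa=\min(k,n-k)$. A *$k$-set* is a subset of $[n]$ of size $k$. We identify a set $S$ with the monomial $\prod_{j\in S}x_j$. For a polynomial $Q$, we write $Q(S)$ for its value at the indicator vector of $S$.

A *circuit* is a directed acyclic graph with one output, in which every node has a path to the output. An input node is labeled by a variable or a constant. Every other node is a *sum gate* or a *product gate* with two children. The *size* is the number of gates.

Each node *produces* a nonempty set of monomials. A variable produces itself, and a constant produces the monomial $1$. A sum gate produces the union of the sets of its children, and a product gate produces their pairwise products. The circuit produces what its output produces. Let $A_v\subseteq[n]$ be the set of indices of the variables that have a path to the node $v$.

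We call a circuit *graded* if:

1. all monomials produced at a node $v$ have the same degree $d_v$, and
2. $A_u\cap A_w=\emptyset$ for the two children $u,w$ of every product gate.

Its *degree* is the degree of its output. All monomials in a graded circuit are multilinear.

Suppose that a graded circuit produces $S$. A *parse tree* of $S$ is built from the output down, by assigning to each visited node $v$ a set $S_v$ that it produces. The output receives $S$. A sum gate passes its set to one child that produces it. A product gate splits its set between its two children. Every node $v$ of a parse tree satisfies
$$S\cap A_v=S_v,\qquad\text{and hence}\qquad |S\cap A_v|=d_v. \tag{1}$$
Indeed, this holds at the output. If it holds at $v$, and $u$ is a child of $v$ in the tree, then $S\cap A_u=S_v\cap A_u=S_u$. At a product gate the last equality uses condition 2.

A *constraint* is a pair $(X,c)$, where $X\subseteq[n]$ and $c$ is an integer with $0\le c\le|X|$. A set $S$ *satisfies* it if $|S\cap X|=c$. When $\kappa\ge18$ we put
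$$\tau=\lfloor\kappa/9\rfloor\ge2 .$$
A constraint is then *narrow* if $|X|<\tau$, and *wide* if $\tau\le|X|\le n-\tau$.

Four standard tools (the shift, swap, envelope and distance lemmas) are stated and proved in **Materials and Methods**.

### An $O(k(n-k))$ circuit by dynamic programming

We first recall the classical upper bound.

**Proposition.** The polynomial $e_k$ has a monotone graded circuit of size at most $2k(n-k+1)$.

*Proof.* Let $E[j,t]=e_t(x_1,\dots,x_j)$. Then $E[j,0]=1$, and
$$E[j,t]=E[j-1,t]+x_jE[j-1,t-1],$$
where the first term is absent if $j=t$. Only the entries with $1\le t\le k$ and $t\le j\le n-k+t$ have to be computed. Each costs at most two gates. ∎

### A scheme for avoiding constraints

The lower bound requires a $k$-set that violates a short list of constraints. Such a set need not exist: every set satisfies one of $(X,0),\dots,(X,|X|)$. The next lemma shows that all unavoidable constraints can be confined to a region in which the set copies a prescribed reference $R$.

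**Lemma (avoidance).** Let $\kappa\ge18$, and let $F$ be a family of $r\le\tau/2$ constraints, each narrow or wide. Let $R\subseteq[n]$ and $i\in R$. There is a real polynomial $Q$ of degree at most $r+1$, nonzero at some $k$-set, such that every $S$ with $Q(S)\ne0$ has the following properties:

- (a) $i\in S$;
- (b) if $S$ satisfies $(X,c)\in F$, then $(X,c)$ is narrow and $S\cap X=R\cap X$.

*Proof.* We proceed in four steps.

*Step 1: choosing the region.* Among the families $G$ of narrow constraints from $F$ with
$$\Big|\bigcup_{(X,c)\in G}X\setminus\{i\}\Big|\le|G|,$$
take a largest one. The empty family qualifies. Define
$$W=\{i\}\cup\bigcup_{(X,c)\in G}X,\qquad U=[n]\setminus W,\qquad k'=k-|R\cap W| .$$
We have $|W|\le|G|+1\le\tau$. Since $\kappa\ge9\tau$,
$$k'\ge8\tau,\qquad |U|-k'\ge8\tau. \tag{2}$$

Let $H$ consist of the narrow constraints in $F\setminus G$. The sets of any nonempty $H'\subseteq H$ cover more than $|H'|$ elements of $U$, as otherwise $G\cup H'$ would qualify. By Hall's theorem, the sets $X\cap U$, for $(X,c)\in H$, have distinct representatives.

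We look for a set of the form $S=(R\cap W)\cup T$ with $T\subseteq U$. For $(X,c)\in F\setminus G$ define
$$\lambda_{X,c}(y)=|R\cap W\cap X|+\sum_{j\in X\cap U}y_j-c,$$
so that $\lambda_{X,c}(T)=|S\cap X|-c$.

*Step 2: avoiding the narrow constraints.* Let $P=\prod_{(X,c)\in H}\lambda_{X,c}$. All coefficients of variables in the factors are $0$ or $1$. Hence the monomial formed by the $|H|$ distinct representatives has a positive coefficient in $P$. Reducing modulo $y_j^2=y_j$ does not change this coefficient, because the non-multilinear monomials of $P$ involve fewer than $|H|$ variables. A nonzero multilinear polynomial cannot vanish on the whole cube, so $P(T)\ne0$ for some $T\subseteq U$. (This is the permanent argument of [15]; Saxton [16] used the same positivity for covers of the cube.)

*Step 3: correcting the size.* Call an integer $t$ *good* if $P(T)\ne0$ for some $T\subseteq U$ of size $t$. By Step 2, some integer is good. We show that $k'$ is good.

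By Bertrand's postulate there are primes $p,q$ with $\tau<p<2\tau<q<4\tau$. The constraints in $H$ are narrow, so every factor of $P(T)$ is an integer of absolute value less than $\tau$. Thus a nonzero value $P(T)$ is divisible by neither $p$ nor $q$. Also, $\deg P\le r<p<q$. The shift lemma and (2) now give two rules:

- if $t<k'$ is good, then $t+p$ is good;
- if $t\ge k'$ is good, then $t-q$ is good.

Apply these rules repeatedly, starting from any good integer. The sequence enters the interval $\{k'-q,\dots,k'+p-1\}$ and stays there. This interval is a complete residue system modulo $p+q$, and both rules add $p$ modulo $p+q$. As $p$ and $p+q$ are coprime, the sequence visits every point of the interval, including $k'$.

*Step 4: avoiding the wide constraints.* Multiply $P$ by the factors $\lambda_{X,c}$ of the wide constraints in $F$, one at a time. We claim that the product remains nonzero at some $k'$-subset of $U$.

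Let $f$ be the current product, let $f(T)\ne0$ with $|T|=k'$, and let $(X,c)$ be the next constraint. If $\lambda_{X,c}(T)\ne0$, we keep $T$. Otherwise put $m=r-|G|$, so that $\deg f<m$. Both $U\cap X$ and $U\setminus X$ have size at least
$$\tau-|W|\ge2r-|G|-1\ge2m-1 .$$
By (2), $T$ and $U\setminus T$ also have size at least $2m-1$. The swap lemma gives a $k'$-subset $T'$ of $U$ with $f(T')\ne0$ and $|T'\cap X|\ne|T\cap X|$. Then $\lambda_{X,c}(T')\ne0$, which proves the claim.

Finally, define
$$Q(y)=\prod_{j\in W\cap R}y_j\prod_{j\in W\setminus R}(1-y_j)\prod_{(X,c)\in F\setminus G}\lambda_{X,c}(y).$$
Its degree is at most $|W|+r-|G|\le r+1$, and by Step 4 it is nonzero at some $k$-set. If $Q(S)\ne0$, then $S\cap W=R\cap W$ and $S$ violates every constraint in $F\setminus G$. Since $i\in R\cap W$, this gives (a). The constraints in $G$ are narrow and their sets lie in $W$, which gives (b). ∎

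### A lower bound for graded circuits

#### Proof overview

Each node of a graded circuit imposes one constraint on its own variables and another on the remaining variables. We connect these constraints into a graph with at most six arcs per gate. A parse tree of a set containing $i$ then yields a walk from $x_i$ to a wide constraint. We charge each arc leaving $(X,c)$ to the $c$-th smallest element of $X$. If few arcs are charged to $i$, the avoidance lemma with reference $R=\{1,\dots,i\}$ gives a $k$-set for which every such walk is blocked.

#### The constraint graph

Let $C$ be a graded circuit of degree $k$ and size $s$, and let $\kappa\ge18$. For each node $v$ define
$$\operatorname{in}(v)=(A_v,\ d_v),\qquad \operatorname{out}(v)=([n]\setminus A_v,\ k-d_v).$$
By (1), a produced set satisfies both pairs at every node of its parse tree. Every node lies in some parse tree, so both pairs are constraints.

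The *constraint graph* has these constraints as its vertices. For each gate $v$ with children $u,w$, it has the arcs
$$\operatorname{in}(u)\to\operatorname{in}(v),\quad \operatorname{in}(w)\to\operatorname{in}(v),\quad \operatorname{out}(v)\to\operatorname{out}(u),\quad \operatorname{out}(v)\to\operatorname{out}(w).$$
If $v$ is a product gate, it also has the arcs
$$\operatorname{in}(u)\to\operatorname{out}(w),\qquad \operatorname{in}(w)\to\operatorname{out}(u).$$
There are at most $6s$ arcs. Every arc $(X,c)\to(X',c')$ has $X\subseteq X'$.

**Lemma (walk).** Suppose that $C$ produces $S$, and let $i\in S$. The constraint graph contains a directed walk from $(\{i\},1)$ to a wide constraint, in which all constraints but the last are narrow. Every constraint $(X,c)$ on the walk has $i\in X$ and is satisfied by $S$.

*Proof.* Fix a parse tree of $S$. Start at $\operatorname{in}(u)=(\{i\},1)$, where $u$ is the leaf of the tree labeled $x_i$. As long as the current constraint $(X,c)$ is narrow, we have $c<\tau$, and we move as follows.

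- Suppose that we are at $\operatorname{in}(u)$. Since $d_u=c<k$, the node $u$ has a parent $v$ in the tree. If $v$ is a sum gate, move to $\operatorname{in}(v)$. If $v$ is a product gate with other child $w$, then $k-c=(k-d_v)+d_w$. Move to $\operatorname{in}(v)$ if $k-d_v\ge d_w$, and to $\operatorname{out}(w)$ otherwise.
- Suppose that we are at $\operatorname{out}(v)$. Since $d_v=k-c>1$, the node $v$ is a gate. Move to $\operatorname{out}(u)$, where $u$ is a child of $v$ in the tree of largest degree.

Each move follows an arc to a constraint $(X',c')$ that is satisfied by $S$ and has
$$k-c'\ge(k-c)/2>\tau .$$
The complement of $X'$ contains $k-c'$ elements of $S$, so $|X'|\le n-\tau$. Hence the new constraint is narrow or wide.

The walk first climbs the tree and afterwards only descends, so it stops. A move is available from every narrow constraint that it reaches, so it stops at a wide one. The sets grow along arcs, and therefore they all contain $i$. ∎

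#### Charging arcs to variables

We say that $i$ *owns* the constraint $(X,c)$ if
$$i\in X\qquad\text{and}\qquad|X\cap[i]|=c .$$
Equivalently, $i$ is the $c$-th smallest element of $X$. In particular, a constraint has at most one owner.

**Theorem (missing monomials).** Let $\kappa\ge18$, and let $C$ be a graded circuit of degree $k$ and size $s\le n\kappa/108$. There is a real polynomial of degree at most $6s/n+1$ that vanishes at every set produced by $C$, but not at every $k$-set.

*Proof.* By averaging, some $i\in[n]$ owns the tails of at most $6s/n$ arcs. Let $F$ consist of those heads of these arcs that are narrow or wide. Then
$$r=|F|\le6s/n\le\kappa/18 .$$
Since $2r$ is an integer, $2r\le\tau$. Let $Q$ be the polynomial given by the avoidance lemma for $F$, $i$ and $R=[i]$. It has the required degree and is nonzero at some $k$-set.

Suppose that $C$ produces a set $S$ with $Q(S)\ne0$. By (a), $i\in S$, so the walk lemma applies. We claim that every constraint on the walk is narrow and is owned by $i$.

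This is true of $(\{i\},1)$. Assume that it is true of one constraint, and let $(X,c)$ be the next one. Then $(X,c)\in F$, and $S$ satisfies it. By (b), it is narrow and
$$|X\cap[i]|=|X\cap S|=c .$$
As $i\in X$, it is owned by $i$. This proves the claim, which contradicts the fact that the walk ends at a wide constraint. ∎

**Theorem (graded circuits).** For all $1\le k\le n-1$, a graded circuit that produces every $k$-set has more than $n\kappa/108$ gates.

*Proof.* For $\kappa\ge18$ this follows from the previous theorem. For $\kappa<18$, all $n$ variables must have a path to the output, so the size is at least $n-1\ge n/2>n\kappa/108$. ∎

### Applications

#### Four models of computation

A *monotone arithmetic circuit* uses $+$, $\times$ and nonnegative real constants. A *tropical circuit* uses real constants and either $(\min,+)$ or $(\max,+)$. A *DNNF* is a circuit of binary AND and OR gates over literals and Boolean constants, in which the two children of each AND gate mention disjoint sets of variables. An arithmetic circuit is *syntactically multilinear* if it satisfies condition 2 above. It is *homogeneous* if every node computes a homogeneous polynomial.

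**Theorem (main).** Let $1\le k\le n-1$. Each of the following has more than $n\min(k,n-k)/108$ gates:

1. a monotone arithmetic circuit for $e_k$, or for any polynomial whose lowest-degree or highest-degree part has the same monomials as $e_k$;
2. a $(\min,+)$ circuit for the sum of the $k$ smallest of $n$ nonnegative numbers, or a $(\max,+)$ circuit for the sum of the $k$ largest;
3. a DNNF that accepts all assignments of weight $k$ and none of smaller weight, in particular a DNNF for "exactly $k$" or "at least $k$";
4. a homogeneous syntactically multilinear circuit for $e_k$ over any field.

Consequently, $e_k$, the two selection problems and the two cardinality constraints have complexity $\Theta(k(n-k))$ in the respective models.

*Proof.* In cases 1–3 we show that the produced monomials of lowest degree, or of highest degree, are exactly the $k$-sets. The envelope lemma and the theorem on graded circuits then give the bound.

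*Case 1.* Remove the nodes that compute zero, replacing a sum with one zero child by its other child. All remaining constants are positive. Nothing cancels, so the circuit produces exactly the monomials of the polynomial it computes.

*Case 2.* Read $\min$ or $\max$ as a sum gate and $+$ as a product gate. The circuit computes the minimum or maximum of expressions $\langle b,x\rangle+\gamma_b$. Here $b$ ranges over the exponent vectors of the produced monomials, and the $\gamma_b$ are constants. Replace $x$ by $tx$, divide by $t$, and let $t\to\infty$. The target function is unchanged, so we may ignore the $\gamma_b$.

For $(\max,+)$, the all-ones input shows that the highest degree is $k$. The unit vectors show that all produced monomials are multilinear. The indicator vector of a $k$-set $S$ then shows that $S$ is produced.

For $(\min,+)$, the all-ones input shows that the lowest degree is $k$. Every produced monomial involves at least $k$ variables. Otherwise, giving its variables weight $0$ and all others weight $1$ would yield the incorrect value $0$. Thus the produced monomials of degree $k$ are $k$-sets. Now give weight $1$ to the elements of a $k$-set $S$ and weight $k+1$ to the rest. The correct value $k$ can only be attained by the monomial $S$.

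*Case 3.* Eliminate the constant false as in Case 1. Read OR as a sum gate, AND as a product gate, and negative literals as constants. By induction, two facts hold at every node. First, every produced monomial is a set whose indicator assignment is accepted; at an AND gate this uses the disjointness of the variables. Second, the set of true variables of every accepted assignment contains a produced set. At the output, the first fact excludes degrees below $k$. The second then shows that every $k$-set is produced.

*Case 4.* Remove the nodes that compute zero as in Case 1. The two children of a sum gate now compute nonzero polynomials of equal degree, since their sum is homogeneous. Hence the circuit is graded. A monomial with a nonzero coefficient at a node is produced at that node, so the circuit produces every $k$-set.

For the last statement, $n\kappa\ge k(n-k)$. The matching upper bounds are the recursion of the proposition in the appropriate semiring. For "exactly $k$", conjoin its first term with $\neg x_j$, and use $E[j,0]=\neg x_1\wedge\dots\wedge\neg x_j$. ∎

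Case 4 separates homogeneous from general syntactically multilinear circuits by a nearly quadratic gap. The usual $O(n\log^2n)$ circuit over $\mathbb C$ expands $\prod_j(1+zx_j)$ by recursive halving and the fast Fourier transform [4]. Its non-scalar products always combine values from disjoint halves, so it is syntactically multilinear. For $k=n/2$, a homogeneous circuit of this kind needs more than $n^2/216$ gates.

#### Probabilities and modular counting

**Corollary.** Let $Z$ be a sum of independent Bernoulli variables with means $p_1,\dots,p_n$, and let $1\le k\le n-1$. A monotone arithmetic circuit that computes $\Pr(Z=k)$, $\Pr(Z\ge k)$ or $\Pr(Z\le k)$ from the inputs $p_j$ and $1-p_j$ has more than $n\kappa/108$ gates.

*Proof.* Let $g(p,q)$ be the polynomial computed when each input $1-p_j$ is replaced by a new variable $q_j$. Its coefficients are nonnegative, so $g(p,\mathbf 1-p)$ and $g(p,\mathbf 1)$ have the same lowest-degree part. For the first two probabilities this part is $e_k(p)$, and Case 1 applies to the circuit with $q=\mathbf 1$. For the third, exchange successes and failures. ∎

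**Corollary.** For $2\le m\le n/2$, the smallest DNNF for "$m$ divides $x_1+\dots+x_n$" has size $\Theta(nm)$.

*Proof.* Set $x_n=1$ and apply Case 3 with $n-1$ variables and $k=m-1$. For the upper bound, keep one node for each prefix and each residue. ∎

#### Circuits that omit monomials

A common way to accelerate a dynamic program is to discard its unlikely states. The degree bound in the theorem on missing monomials shows that this saves almost as much as any graded circuit can.

**Theorem (omissions).** Let $n\ge36$ be even, let $k=n/2$, and let $0<\delta\le1/2$. Let $s(\delta)$ be the smallest size of a graded circuit that produces at least a $1-\delta$ fraction of the $k$-sets. Then
$$\min\Big\{\frac{n^2}{216},\ \frac n6\Big(\log_4\frac1\delta-1\Big)\Big\}\ \le\ s(\delta)\ \le\ O\Big(n\log n\,\log\frac n\delta\Big).$$

*Proof.* Consider such a circuit of size $s\le n^2/216$, and put $D=\lfloor6s/n\rfloor+1\le k$. By the theorem on missing monomials and the distance lemma, the number of $k$-sets that it misses is at least
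$$\binom{n-2D}{k-D}\ge4^{-D}\binom nk .$$
Here we used $\binom{2a}{a}\le4\binom{2a-2}{a-1}$. Thus $D\ge\log_4(1/\delta)$, which is the lower bound.

For the upper bound, halve $[n]$ recursively into fewer than $2n$ intervals, and put $\Lambda=\frac12\ln(4n/\delta)$. For an interval $I$, keep only the degrees $d$ with $|d-|I|/2|\le\sqrt{\Lambda|I|}$. Compute the entries of $I$ by convolving the kept entries of its two halves, and drop empty sums. This takes $O(\Lambda|I|)$ gates for $I$, and $O(\Lambda n\log n)$ gates in total.

A $k$-set is produced if its count in every interval is kept. By Hoeffding's inequality for sampling without replacement [17], a uniformly random $k$-set fails this condition in a given interval with probability at most $2e^{-2\Lambda}=\delta/(2n)$. A union bound completes the proof. ∎

## Discussion

We have determined the monotone circuit complexity of the elementary symmetric polynomials up to a constant factor, in every degree. Multiplying intermediate results, and reusing them across many different partitions of the variables, saves at most a constant factor over the Pascal recursion. The proof never examines coefficients, which is why it applies equally to optimization and to knowledge compilation.

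Two features make the bound tight. A constraint is charged to one variable, however many variables it involves, so no arc is counted twice. In addition, a narrow constraint that is violated over the integers is violated modulo every large prime. This lets us alternate between two primes in Hegedűs's lemma and reach the size $k$ exactly.

Several questions remain. First, we did not optimize the constant $1/108$, whereas Markov's bound for skew circuits is exact. Second, our bound counts sums and products together, and does not bound the number of products alone. Third, the bounds for circuits that omit monomials differ by logarithmic factors. Finally, identity (1) relies on the syntactic disjointness of the factors of a product. The proof therefore does not cover general homogeneous circuits, or subtraction-free circuits with division.

## Materials and Methods

The lemmas in this section are known or are routine variants of known facts. We include proofs of the forms that we use.

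### Shifting the size by a prime

The following is a form of Hegedűs's lemma [12]; see also [11, 18].

**Lemma (shift).** Let $p$ be a prime, and let $P$ be an integer polynomial of degree less than $p$ in the variables $(y_j)_{j\in U}$. Suppose that $P(T)\not\equiv0\pmod p$ for some $T\subseteq U$. If $|U\setminus T|\ge2p-1$, then $P$ is nonzero at a set of size $|T|+p$. If $|T|\ge2p-1$, then $P$ is nonzero at a set of size $|T|-p$.

*Proof.* Choose $V\subseteq U\setminus T$ of size $2p-1$, and fix the variables outside $V$ according to $T$. On the cube, the result equals a multilinear integer polynomial $\sum_{|I|<p}a_I\prod_{j\in I}y_j$ with $a_\emptyset=P(T)$. Hence
$$\sum_{J\subseteq V,\ |J|=p}P(T\cup J)=\sum_{|I|<p}a_I\binom{2p-1-|I|}{p-1}.$$
The binomial coefficient is the product of the integers from $p+1-|I|$ to $2p-1-|I|$, divided by $(p-1)!$. It is divisible by $p$ when $1\le|I|<p$, and it is $1$ modulo $p$ when $I=\emptyset$. So the sum is congruent to $P(T)$, and one of its terms is nonzero. For the second statement, apply the first to $P(\mathbf 1-y)$ and $U\setminus T$. ∎

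### Changing one count at a fixed size

The next lemma rests on the fact that a polynomial supported on a single vertex of a cube has full degree [19].

**Lemma (swap).** Let $f$ be a real polynomial of degree less than $m$ in $(y_j)_{j\in U}$, and let $f(T)\ne0$ for some $T\subseteq U$. Suppose that $T$, $U\setminus T$, $U\cap X$ and $U\setminus X$ all have at least $2m-1$ elements. Then some $T'\subseteq U$ has $|T'|=|T|$, $f(T')\ne0$ and $|T'\cap X|\ne|T\cap X|$.

*Proof.* Classify the elements of $U$ in a $2\times2$ table, by membership in $T$ and in $X$. If a cell has fewer than $m$ elements, then both adjacent cells have at least $m$. So one of the two diagonals has at least $m$ elements in each of its cells. This gives disjoint pairs $(a_1,b_1),\dots,(a_m,b_m)$ with $a_j\in T$ and $b_j\notin T$, such that $X$ contains all the $a_j$ and no $b_j$, or all the $b_j$ and no $a_j$.

For $z\in\{0,1\}^m$, obtain $T_z$ from $T$ by replacing $a_j$ with $b_j$ whenever $z_j=1$. The function $z\mapsto f(T_z)$ has degree less than $m$, so
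$$\sum_z(-1)^{z_1+\dots+z_m}f(T_z)=0 .$$
The term $z=0$ is nonzero, so $f(T_z)\ne0$ for some $z\ne0$. All swaps change the count in $X$ in the same direction. Thus $T'=T_z$ has the required properties. ∎

### Extracting the monomials of extreme degree

This construction is due to Jerrum and Snir [1]; see also [2].

**Lemma (envelope).** Suppose that the monomials of lowest degree produced by a circuit are exactly the $k$-sets. Then a graded circuit of no larger size produces every $k$-set. The same holds with "highest" in place of "lowest".

*Proof.* Let $d_v$ be the lowest degree produced at $v$. Working from the inputs up, replace each sum gate whose children have different values of $d$ by the child with the smaller value. Then delete the nodes with no path to the output. By induction, each remaining node $v$ produces exactly the monomials of degree $d_v$ that it produced before.

Suppose that the children of a product gate now share a variable $x_j$. Each child produces a monomial containing $x_j$, so the gate produces one divisible by $x_j^2$. Then so does the output, which is impossible. The circuit is therefore graded. The argument for the highest degree is symmetric. ∎

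### Counting the nonzeros of a polynomial

The last lemma is from Amireddy et al. [20, Lemma 5.1.6].

**Lemma (distance).** Let $0\le D\le\min(k,n-k)$. A real polynomial $Q$ of degree at most $D$ that is nonzero at some $k$-set is nonzero at no fewer than $\binom{n-2D}{k-D}$ of them.

*Proof.* We may take $Q$ to be multilinear, and we use induction on $D$. The claim is clear if $Q$ is constant on the $k$-sets, and in particular if $D=0$. Otherwise $Q(T\cup\{a\})\ne Q(T\cup\{b\})$ for some $(k-1)$-set $T$ and some $a,b\notin T$. The polynomial
$$Q'=Q|_{y_a=1,\,y_b=0}-Q|_{y_a=0,\,y_b=1}$$
has $n-2$ variables and degree at most $D-1$, and it is nonzero at $T$. By induction it is nonzero at no fewer than $\binom{n-2D}{k-D}$ sets of size $k-1$. Each of them extends, by $a$ or by $b$, to a different $k$-set at which $Q$ is nonzero. ∎

## References

1. M. Jerrum and M. Snir, "Some exact complexity results for straight-line computations over semirings," *J. ACM*, vol. 29, 1982.
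2. S. Jukna, *Tropical Circuit Complexity: Limits of Pure Dynamic Programming*. Springer, 2023.
3. A. Darwiche, "Decomposable negation normal form," *J. ACM*, vol. 48, 2001.
4. P. Bürgisser, M. Clausen, and M. A. Shokrollahi, *Algebraic Complexity Theory*. Springer, 1997.
5. M. Ajtai, J. Komlós, and E. Szemerédi, "Sorting in $c\log n$ parallel steps," *Combinatorica*, vol. 3, 1983.
6. S. Jukna, "Monotone arithmetic circuit complexity of elementary symmetric polynomials?," question on Theoretical Computer Science Stack Exchange.
7. W. Baur and V. Strassen, "The complexity of partial derivatives," *Theoret. Comput. Sci.*, vol. 22, 1983.
8. P. Hrubeš and A. Yehudayoff, "Homogeneous formulas and symmetric polynomials," *Comput. Complexity*, vol. 20, 2011.
9. P. Chatterjee and P. Hrubeš, "New lower bounds against homogeneous non-commutative circuits," arXiv:2301.01676, 2023.
10. R. Raz, A. Shpilka, and A. Yehudayoff, "A lower bound for the size of syntactically multilinear arithmetic circuits," *SIAM J. Comput.*, vol. 38, 2008.
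11. N. Alon, M. Kumar, and B. L. Volk, "Unbalancing sets and an almost quadratic lower bound for syntactically multilinear arithmetic circuits," arXiv:1708.02037, 2017.
12. G. Hegedűs, "Balancing sets of vectors," *Studia Sci. Math. Hungar.*, vol. 47, 2010.
13. A. A. Markov, "On minimal switching-and-rectifier networks for monotone symmetric functions" (in Russian), *Problemy Kibernetiki*, vol. 8, 1962.
14. H. Fournier, G. Malod, M. Szusterman, and S. Tavenas, "Nonnegative rank measures and monotone algebraic branching programs," in *Proc. FSTTCS*, LIPIcs vol. 150, 2019.
15. N. Alon, "Combinatorial Nullstellensatz," *Combin. Probab. Comput.*, vol. 8, 1999.
16. D. Saxton, "Essential covers of the cube by hyperplanes," *J. Combin. Theory Ser. A*, vol. 120, 2013.
17. W. Hoeffding, "Probability inequalities for sums of bounded random variables," *J. Amer. Statist. Assoc.*, vol. 58, 1963.
18. P. Hrubeš, S. Natarajan Ramamoorthy, A. Rao, and A. Yehudayoff, "Lower bounds on balancing sets and depth-2 threshold circuits," in *Proc. ICALP*, 2019.
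19. N. Alon and Z. Füredi, "Covering the cube by affine hyperplanes," *European J. Combin.*, vol. 14, 1993.
20. P. Amireddy, A. R. Behera, M. Paraashar, S. Srinivasan, and M. Sudan, "Low degree local correction over the Boolean cube," arXiv:2411.07374, 2024.
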